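\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\title{Finiteness of minimal models of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Bigc}{Big}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
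\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\begin{abstract}
We prove that a complex projective threefold has only finitely many minimal models up to isomorphism. The case that was open is Kodaira dimension zero. There we prove Morrison's cone conjecture for the movable cone of every terminal Calabi--Yau threefold. The proof combines Wronskians, reduction modulo $p$ and heights with a recent structure theorem for limits of Ricci-flat metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are complex unless we say otherwise, and minimal models are projective, $\mathbb Q$-factorial and terminal.

From dimension three on, a variety can have many minimal models. One asks how they are related, and how many there are. The first question has a good answer: they are connected by flops \cite{bchm,kawamata-flop}. Hashizume \cite{hashizume} extended this to log minimal models of lc pairs, after small modifications.

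For the second question, the expected answer is that there are finitely many up to isomorphism. Kawamata \cite{kawamata-cone} proved this for threefolds of positive Kodaira dimension, and Li \cite{li} proved it when $\kappa\geq\dim-2$. For Calabi--Yau threefolds it is predicted by the cone conjecture of Morrison \cite{morrison} and Kawamata. That conjecture is known for special families \cite{cantat-oguiso,glsw}, for finite quotients of products of abelian and symplectic varieties \cite{gachet}, and for rationally connected threefold pairs \cite{xu}. Szendr\H{o}i \cite{szendroi} proved finiteness results for smooth Calabi--Yau threefolds with a polarization of bounded degree.

We settle the question in dimension three.

\begin{thm}\label{thm--main}
A smooth projective threefold has only finitely many minimal models up to isomorphism.
\end{thm}

For a cone $C$, let $C^+$ be the cone generated by the rational points of its closure.

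\begin{thm}\label{thm--cone}
Let $X$ be a projective $\mathbb Q$-factorial terminal threefold with $K_X\equiv0$. Then
\begin{itemize}
\item $\Bir(X)$ acts on $\Mov(X)^+$ with a rational polyhedral fundamental domain,
\item $\operatorname{Aut}(X)$ acts on $\Nef(X)^+$ with a rational polyhedral fundamental domain, and
\item $X$ has only finitely many minimal models up to isomorphism.
\end{itemize}
\end{thm}

This is the cone conjecture in Morrison's form. Kawamata's form asks in addition that the rational boundary classes be effective, which we neither prove nor use. Two recent preprints are used as black boxes. One is \cite{gachet}, for quotients of abelian threefolds and of products of a K3 surface with an elliptic curve. The other is the complex structure theorem of \cite{limits}, which we use only in the form stated as Theorem \ref{thm--limit}.

The heart of the paper is Theorem \ref{thm--reduced}: on a fixed simply connected Calabi--Yau threefold, an integral big class $L$ of large volume is the midpoint of two other integral big classes. Suppose this fails, and rescale $L$ to volume one. We show that only boundedly many curves have very small degree, and that they can be blown up so that all Seshadri constants are bounded below. An arithmetic argument then bounds the diameter of the Ricci-flat metric on a specialization of the threefold. Finally, the limit of these metrics supplies the missing integral class.

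Several ideas come from elsewhere. Proposition \ref{prop--wronskian} combines the differentiation method of \cite{ekl,hwang-keum} with the instability flag of \cite{kempf,rr}. The chain of ideals in Proposition \ref{prop--contract} goes back to Clemens \cite[Lecture 16]{ckm}; see \cite{brown-wemyss} for the general contractibility problem. Proposition \ref{prop--height} is an analogue of the period theorem of Masser and W\"ustholz \cite{mw}, and its Wronskian estimate follows Cartan and Ahlfors. The comparison of a general point with the diagonal, on a torsor over $X\times X$, is an idea that we associate with recent work on nonvanishing (cf.\ \cite{abundance}).

Section \ref{sec2} fixes notation and states the quoted results. Section \ref{sec3} contains the proofs. Section \ref{sec4} shows by examples that neither marked models nor log minimal models of lc pairs need be finite in number.

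\section{Preliminaries}\label{sec2}

\step{Divisors and cones.}
We write $N^1(X)$ for the lattice of numerical classes of Cartier divisors. For classes, $\xi\leq\xi'$ means that $\xi'-\xi$ is pseudo-effective.

\begin{defn}
A big class $L\in N^1(X)$ is \emph{reduced} if there is no $0\neq\alpha\in N^1(X)$ such that $L+\alpha$ and $L-\alpha$ are both big.
\end{defn}

If $L$ is reduced, then $0$ is the only integral class $\alpha$ with $0\leq\alpha\leq L/2$. Every extreme point of the convex hull of $\Bigc(X)\cap N^1(X)$ is reduced.

\begin{thm}[{\cite[3.8, 4.1, 4.14]{looijenga}}]\label{thm--looijenga}
Let $\Lambda$ be a lattice, and let $\Gamma\subset\mathrm{GL}(\Lambda)$ preserve an open convex cone $C\subset\Lambda_{\mathbb R}$ containing no line. The following are equivalent.
\begin{itemize}
\item $\Gamma$ has finitely many orbits on the extreme points of the convex hull of $C\cap\Lambda$.
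\item $C\subset\Gamma\cdot\Pi$ for some rational polyhedral cone $\Pi\subset\overline C$.
\item $\Gamma$ acts on $C^+$ with a rational polyhedral fundamental domain.
\end{itemize}
For any rational polyhedral $\Pi\subset\overline C$, only finitely many $\gamma$ satisfy $\gamma\Pi\cap\Pi\cap C\neq\emptyset$.
\end{thm}

\begin{lem}\label{lem--count}
Let $A$ be a nef and big divisor on a smooth projective threefold. Let $S\in|A|$ and $\Gamma\in|A|_S|$ be smooth and connected. If $\cG$ is a vector bundle with $\mu_{\max}(\cG|_\Gamma)\leq tA^3$ and $t\geq1$, then $h^0(\cG)\leq8t^3A^3\operatorname{rk}\cG$.
\end{lem}

\begin{proof}
Filtering by the orders along $S$ and $\Gamma$ gives $h^0(\cG)\leq\sum_{a+b\leq t}h^0(\cG(-(a+b)A)|_\Gamma)$.
\end{proof}

\step{Models.}
A \emph{Calabi--Yau threefold} is a variety $X$ as in Theorem \ref{thm--cone}. Inside $\Bigc(X)$, the cone $\Mov(X)$ is the locally finite union of the locally rational polyhedral nef cones of the marked minimal models \cite{kawamata-cone}. We call $X$ \emph{strict} if it is smooth and simply connected. Then $H^1(\OO_X)=H^2(\OO_X)=0$, and $T_X$ is stable for every polarization. All minimal models of a strict $X$ are strict and have the same Euler number \cite{kollar-flops}.

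\step{Reduction modulo $p$.}
This means spreading out over a finitely generated ring and passing to a general geometric closed fibre. A class that is not pseudo-effective remains so, since it is negative on a covering family of curves \cite{bdpp}. We write $F$ for the $q$-th power Frobenius, and let $q=p^e\to\infty$ with all else fixed. On a smooth threefold with trivial canonical bundle, Riemann--Roch gives
\begin{equation}\label{eq--frob}
c_1(F_*L)\equiv q^2L,\qquad \chi(F^*Q\otimes L)=q^3\chi(Q)+q^2\,L\cdot[Q]
\end{equation}
for a line bundle $L$ and a sheaf $Q$ of dimension at most one. The Brian\c con--Skoda theorem gives $I^{4q}\subset I^{[q]}$ for every ideal $I$.

\step{Limits of Ricci-flat metrics.}
Let $(X_i,\omega_i)$ be compact Ricci-flat K\"ahler threefolds with volumes in $[1,2]$ and bounded diameters. A subsequence has a Gromov--Hausdorff limit $Z$. By \cite{cheeger-colding,cheeger-naber}, the convergence is smooth on an open set $\mathcal R$ whose metric completion is $Z$. Moreover, $Z\setminus\mathcal R$ can be cut off by functions whose gradients tend to zero in $L^s$ for every $s<4$. Caccioppoli's inequality and Moser iteration therefore give:
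\begin{itemize}
\item[(R)] If $u\geq0$ satisfies $\Delta u\geq-Cu$ on $\mathcal R$ and lies in $L^5$ near a point of $Z$, then $u$ is bounded and $\nabla u\in L^2$ near that point.
\end{itemize}

\begin{thm}[\cite{limits}]\label{thm--limit}
The space $Z$ has the structure of a normal complex space whose smooth locus is $\mathcal R$ with its limit complex structure.
\end{thm}

When the classes $[\omega_i]$ are integral, this is due to Donaldson and Sun \cite{donaldson-sun}. We need it without that assumption.

\section{Proofs of main results}\label{sec3}

We prove four independent propositions, and then combine them in Theorem \ref{thm--reduced}.

\subsection{Wronskians at a general point}

Let $V$ be a smooth projective variety with $K_V=0$, and $U\subset V$ an open set whose complement has codimension at least two. Let $P\to U$ be the identity or a $\mathbb G_a$-torsor, and put $n=\dim P$. Then $T_P$ descends to a bundle $\cA$ on $U$, which is $T_U$ or an extension of $T_U$ by $\OO_U$.

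Let $N$ be a line bundle on $V$. Fix a finite-dimensional subspace of $H^0(P,N)$ which defines a birational map, and which is $\mathbb G_a$-stable in the torsor case. Let $N'$ be its free part on a smooth projective model of $P$. At a very general point, let $\varepsilon$ be the Seshadri constant of $N'$, and $T$ the supremum of the multiplicities of members of $|N'|_{\mathbb Q}$. Thus $\varepsilon\leq\vol(N')^{1/n}\leq T$.

\begin{prop}\label{prop--wronskian}
There is a constant $C=C(n)$ for which the following hold.
\begin{enumerate}
\item If $T>C\varepsilon$, there is a saturated subsheaf $0\neq\cF\subsetneq\cA$, invariant under all automorphisms of the data, with $0\leq c_1(\cA/\cF)\leq(C/T)N$. Through a very general point there is a subvariety $Z$ of positive dimension, generically tangent to $\cF$, along which some member of $|N'|_{\mathbb Q}$ has multiplicity at least $T/2$.
\item Suppose that $V=X\times X$ with $\dim X=3$, that $U=U_0\times U_0$, and that the diagonal lifts to $\widetilde\Delta\subset P$. Let $S$ be the limit of $1/k$ times the average order of $H^0(kN')$ along $\widetilde\Delta$. Then $N-(S-3T)E$ is pseudo-effective on the blow-up of the diagonal, where $E$ is the exceptional divisor.
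\end{enumerate}
\end{prop}

\begin{proof}
Take $k$ large, and a basis $s_1,\dots,s_\ell$ of $H^0(kN')\subset H^0(P,kN)$. At a general point, let $r_m$ be the dimension of the space of leading forms of degree $m$. By concavity of $\vol^{1/n}$, the number $\delta=\sum mr_m$ lies between $\ell kT/(n+2)$ and $\ell kT$.

Consider the minors $\det(\partial^{a_j}s_i)$ in which $r_m$ of the multi-indices $a_j$ have length $m$. They transform as a tensor, because all minors of lower total order vanish identically. They are also $\mathbb G_a$-invariant. So they define a nonzero section
\[
W\in H^0\Bigl(U,\ \OO(\ell kN)\otimes\bigotimes_m\textstyle\bigwedge^{r_m}\operatorname{Sym}^m\cA^\vee\Bigr).
\]
By \cite{kempf,rr}, $W$ determines canonical weights $w_1\geq\dots\geq w_n\geq0$ with sum $\delta$, and a canonical flag of saturated subsheaves $\cB_j\subset\cA^\vee$ of rank $j$, one for each $j$ with $w_j>w_{j+1}$. The flag is trivial if $W$ is generically semistable. These have two properties.
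\begin{itemize}
\item[(a)] At a general point, in any basis adapted to the flag, $(w_j)$ lies in the convex hull of the weights occurring in $W$.
\item[(b)] The class $\ell kN+\sum(w_j-w_{j+1})c_1(\cB_j)$ is $\mathbb Q$-effective.
\end{itemize}
The section in (b) is obtained by evaluating a semi-invariant of the Levi subgroup on the leading part of $W$. By \cite{campana-paun}, a subsheaf of the cotangent bundle of a non-uniruled manifold has $c_1\leq K$. Hence $c_1(\cB_j)\leq0$.

We prove (2). Choosing the basis $s_i$ adapted to $\widetilde\Delta$, we see that $W$ vanishes along the diagonal to order at least $\ell k(S-T-o(1))$. Apply (b) on the blow-up, after dividing $W$ by this power of the equation of $E$. There $c_1(\cB_j)\leq K=2E$, and $\sum(w_j-w_{j+1})\leq\ell kT$. This gives (2).

We prove (1). Let $B_t(x)$ be the intersection of all $D\in|N'|_{\mathbb Q}$ with $\mult_xD>t$. For very general $x$, the differentiation lemma \cite[Proposition 2.3]{ekl} gives
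\[
\mult_ZD\geq\mult_xD-t\quad\text{for every component $Z$ of $B_t(x)$.}
\]
For $\varepsilon<t<T$ we have $1\leq\dim_xB_t(x)<n$. So there is $t\leq2^n\varepsilon$ for which this dimension is the same at $t$ and $2t$. Let $Z\ni x$ be a component of $B_t(x)$ of that dimension.

For $y\in Z$ we have $B_t(y)\subset B_{2t}(x)$. For very general $y\in Z$, the only component of $B_{2t}(x)$ through $y$ is $Z$. By dimension, $Z$ is then a component of $B_t(y)$. Hence every leading form at $y$ has degree at most $kt$ in the direction of any $v\in T_yZ$.

Choose an adapted basis containing $v$. By (a), the weight attached to $v$ is at most $\ell kt$, whereas $w_1\geq\delta/n$. If $C$ is large, there is therefore a first $j$ with $w_j-w_{j+1}\geq\delta/2n^2$, and $T_yZ$ lies in $\cF=\cB_j^\perp$. Now (b) gives the bound on $c_1(\cA/\cF)=-c_1(\cB_j)$.
\end{proof}

\subsection{A criterion for contractibility}

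\begin{prop}\label{prop--contract}
Let $\XX$ be a smooth formal threefold over an algebraically closed field of characteristic zero. Assume that its reduced scheme is a connected projective curve, on whose components $K_\XX$ has degree zero. Suppose that $H^1(\OO_\XX)=0$, and that $H^1(\Omega_\XX)$ and $H^1(T_\XX)$ are finite-dimensional. Then $\XX$ is the completion, along the exceptional curve, of a small resolution of a complete isolated singularity.
\end{prop}

\begin{proof}
We use induction on $\nu=h^1(\Omega_\XX)$, over all ground fields at once.

\step{Step 1.} We collect some general facts.

The functor $H^1$ is right exact. So every nonempty projective subscheme $W\subset\XX$ has $H^1(\OO_W)=0$ and $\chi(\OO_W)\geq1$. In particular the components are smooth and rational, and any two meet transversally. Line bundles are determined by their degrees, so those of nonnegative degrees are globally generated. Each component $C$ contributes an independent quotient $H^1(\omega_C)$ of $H^1(\Omega_\XX)$. Hence there are at most $\nu$ components, and the completion along a proper subcurve has smaller $\nu$.

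Call $\XX$ \emph{contractible} if some global functions generate an ideal of definition. It suffices to prove this. Indeed, by Grothendieck's existence theorem $\XX$ then comes from a projective morphism to $\operatorname{Spec}H^0(\OO_\XX)$. This morphism is birational, as no curve has both $\deg K=0$ and $H^1(\OO)=0$. It is small because $\nu<\infty$.

Consider a deformation of $\XX$ over a complete local base $B$. By a curve in a geometric fibre we mean one lying in a subscheme proper over $B$. By Nakayama's lemma, the completion of the fibre along a connected curve satisfies our hypotheses with no larger $\nu$. Likewise, each fibre contains at most $\nu$ irreducible curves. In particular no curve moves in the trivial deformation over a power series ring in $t$, since the substitutions $t\mapsto\lambda t$ would give infinitely many curves.

A Cohen--Macaulay curve $W\subset\XX$ is locally unobstructed, and its normal sheaf has $\chi=0$. Consequently:
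\begin{itemize}
\item[($\dagger$)] If $W$ is an isolated point of the Hilbert scheme and $B$ is smooth, then the deformation space of $W$ over $B$ is finite over $B$, and its components have dimension $\dim B$.
\end{itemize}

The versal deformation of $\XX$ has a smooth base, since $H^2$ vanishes. We claim that the curves in its geometric generic fibre are disjoint and have normal bundle $\OO(-1)^2$. Let $\Gamma$ be one such curve, or the union of two that meet, and let $\mathcal N$ be the image of $T$ in its normal sheaf. The Kodaira--Spencer classes generate $H^1(T|_\Gamma)$, by Nakayama's lemma. Derivations of the base extend to the algebraic closure of its function field, so these classes vanish in $H^1(\mathcal N)$. Thus $H^1(\mathcal N)=0$. This proves the claim, because $\chi(\mathcal N)=-1$ when $\Gamma$ has a node.

\step{Step 2.} Suppose that the curve is reducible.

By induction each component $C$ is contractible. It can be flopped, in $\XX$ and in any deformation, by the involution of the contracted double point \cite{kollar-flops}, \cite[11.10]{kollar-mori}. The flop preserves our hypotheses. It also preserves $\nu$: on the contracted space the direct images of $\Omega$ agree, and the involution identifies the two sheaves $R^1$. So we can continue to flop components.

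Fix an ample $D$, and repeatedly flop a component of positive degree, carrying along the versal deformation. By ($\dagger$), each flop changes the degree of at least one curve of the generic fibre from positive to negative. It leaves the remaining curves unchanged, as they are disjoint. So the process stops. At the end $-D$ is ample, again by ($\dagger$).

Flops preserve sections. Hence the sections of $-D$ on $\XX$ have an ideal of definition as base ideal. Multiplying them by sections of $D$ shows that $\XX$ is contractible.

\step{Step 3.} Suppose that the curve is irreducible. Call it $C$, with ideal $I$.

A \emph{chain} is a sequence $I=J_1\supset J_2\supset\cdots$ of ideals with $L_k=J_k/J_{k+1}\simeq\OO_C(-1)$. Put $Z_k=V(J_k)$, so that $\chi(\OO_{Z_k})=1$. Let $\cG_k$ be $J_k/IJ_k$ modulo torsion. Its summands have degree at least $-1$, by Step 1.

Suppose a chain cannot be continued beyond $J=J_k$, so that $\cG_k$ is nef. The sheaf $\OO_{Z_k}$ is filtered by $\OO_C$ and copies of $\OO_C(-1)$, and the ideal of any point $x$ in it is filtered by copies of $\OO_C(-1)$. Hence $H^1(J^j/J^{j+1})=0$ for all $j$, and $H^1(\mathfrak m_xJ/J^2)=0$. So $J$ is globally generated and $\XX$ is contractible. We may therefore assume that every chain can be continued.

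Let $B$ be the smooth base of the versal deformation of the pair $(\XX,C)$. Let $B_5\subset B$ be the closed locus where there is a chain reaching $J_5$. We claim that
\begin{equation}\label{eq--codim}
\operatorname{codim}B_5\geq7.
\end{equation}
Since $B$ is smooth, it suffices to check this in one family containing $(\XX,C)$.

We have $I/I^2=\OO(-1)\oplus\OO(3)$. Let $x,y$ be corresponding local generators on the overlap of two affine charts. Reglue the charts by $y\mapsto y+\sum_{k=1}^4g_kx^k$, where the $g_k$ run through successively chosen large spaces of functions. For $J_2$ to exist, $g_1$ must vanish in $H^1(\OO(-4))$. These are three conditions.

For $2\leq k\leq4$ we have $0\to\cA_k\to\cG_k\to\cB_k\to0$, where $\cB_k$ is the image in $I/I^2$. Multiplication embeds $L_a\otimes L_{k-a}$ in $\cA_k$. Varying $g_k$ fixes $Z_k$ and changes the class of this extension arbitrarily. We shall see that $\deg\cB_k>0$. So a quotient $\OO(-1)$ of $\cG_k$ is unique and nonzero on $\cA_k$, and $Z_{k+1}$ remains generically curvilinear.

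For $k=2$ we have $\cA_2=\OO(-2)$ and $\cB_2=\OO(3)$. The extensions with a quotient $\OO(-1)$ form the cone over a twisted cubic, which gives two conditions. Then $L_2=L_1^2(p)$ for a point $p$, and $\cB_3=\OO(2)$.

If $\deg\cA_3\geq-1$, the existence of $J_4$ imposes at least two more conditions. Otherwise the extension must lie on the cone over a conic, which is one condition. Then $\cB_4=\OO(1)$ and $L_3=L_1L_2(p')$, where $p'$ is the parameter on the conic. The equality $p'=p$ is a further condition. If $p'\neq p$, then $\cA_4$ contains both $L_1^4(2p)$ and $L_1^4(p+p')$. So $\deg\cA_4\geq-1$, and the existence of $J_5$ is a further condition. This proves (\ref{eq--codim}).

\step{Step 4.} We derive a contradiction.

Suppose that $\dim\Hom(J_j,\OO_C(-1))=1$ for all $j<k$. We show that $Z_k$ is isolated in the Hilbert scheme. A deformation $W_t$ of $Z_k$ is supported on $C$, by Step 1, and $I/I_{W_t}$ is semistable with $\chi=0$. No such sheaf has a section, because $\chi(\OO_W)\geq1$ for all $W$. So the ample theta divisor on their projective moduli space is empty, and that space is finite. Thus $I/I_{W_t}$ is filtered by copies of $\OO_C(-1)$, and $W_t=Z_k$.

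If this holds for all $k$, then by ($\dagger$) each $Z_k$ deforms to the generic fibre described in Step 1. The deformation has $h^0(\OO)=1$, so it is a reduced irreducible curve of degree $k$. This gives infinitely many curves, which is absurd.

So there is a first $k$ with $h=\dim\Hom(J_k,\OO_C(-1))\geq2$, and $k\geq2$. Uniqueness of $Z_{k-1}$ gives $e=\dim\Hom(\OO_C(-1),\OO_{Z_k})\leq1$. On the deformation space of $Z_k$ over $B$, Serre duality shows that $R\Hom(J_k,\OO_C(-1))$ is a complex $\OO^h\to\OO^{h+e}\to\OO^e$. So the locus $\dim\Hom\geq2$ has codimension at most $2(2+e)\leq6$. By ($\dagger$) and (\ref{eq--codim}), it has a point $b$ not lying over $B_5$.

Complete the fibre at $b$ along the connected curve $C_b\cup Z_{k,b}$. The result is contractible: by induction and Step 2 if this curve is reducible, and by Step 3 if it is not. Every subscheme with $\chi(\OO)=1$ then lies in the scheme-theoretic fibre of the contraction. That fibre lies on a normal surface \cite{reid}, so such subschemes are determined by their multiplicities. But the kernels of the nonzero maps $J_{k,b}\to\OO_{C_b}(-1)$ define infinitely many of them with the same multiplicities. This is the contradiction.
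\end{proof}

\subsection{Heights and diameters}

Let $H$ be an ample $\mathbb Q$-divisor on a smooth threefold $X'$, with $1\leq H^3\leq2$. We call $(X',H)$ \emph{$\varepsilon$-positive} if there are a birational morphism $\pi\colon Y\to X'$ from a smooth projective variety and an exceptional $\mathbb Q$-divisor $G\geq0$ such that $M=\pi^*H-G$ is ample, with Seshadri constant greater than $\varepsilon$ at every point. A \emph{specialization} of $(X',H)$ is a complex fibre of a smooth family obtained by spreading it out over a finitely generated $\mathbb Q$-algebra.

\begin{prop}\label{prop--height}
Let $X$ be a strict Calabi--Yau threefold and $\varepsilon\in(0,1)$ a rational number. There is $D=D(X,\varepsilon)$ with the following property. If $X'$ is a minimal model of $X$ and $(X',H)$ is $\varepsilon$-positive, then on some specialization of $(X',H)$ the Ricci-flat metric in the class $H$ has diameter at most $D$.
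\end{prop}

\begin{proof}
Fix a holomorphic volume form $\Omega$. For sufficiently divisible $k$, put $m=\varepsilon k$ and $r=\binom{m+3}3$. For sections $s_1,\dots,s_r$ of $kH$, put
\[
W(s_1,\dots,s_r)=\det\bigl(\partial^as_i/a!\bigr)_{|a|\leq m}\cdot(dx_1dx_2dx_3/\Omega)^{rm/4}\in H^0(rkH).
\]
This does not depend on the coordinates $x$ or on the trivialization.

Let $\omega\in H$ be the Ricci-flat metric. Give $H$ a Hermitian metric with curvature $\omega$, and let $\mu$ be the volume measure of mass one. We first prove:
\begin{itemize}
\item[($*$)] Given $g>0$, suppose that the diameter exceeds some $D(\varepsilon,g)$. Let $\psi$ be continuous and $\omega$-plurisubharmonic. Let $\Phi$ be the supremum of $\frac1{rk}\log|W(s_1,\dots,s_r)|$ over all sections with $|s_i|\leq e^{k\psi}$. Then for large $k$
\[
\int\Phi\,d\mu\leq\int\psi\,d\mu-g-\frac\varepsilon8\log\int|\Omega|^2.
\]
\end{itemize}
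In Steps 1 and 2, the letter $C$ denotes absolute constants.

\step{Step 1.} Give $V=H^0(kH)$ any Hermitian norm, and let $B$ be its Bergman function. We show that, in coordinates orthonormal at the point considered,
\begin{equation}\label{eq--plucker}
|\det(\partial^as_i/a!)|\leq\|s_1\wedge\dots\wedge s_r\|\,B^{r/2}e^{rk\theta},\qquad\theta\geq0,\quad\int\theta\,d\mu\leq C.
\end{equation}

Let $\cK_j$ be the kernel of the map from $V\otimes\OO$ to the bundle of $(j-1)$-jets of $kH$. On a dense open set, $\cK_j/\cK_{j+1}=\operatorname{Sym}^j\Omega_{X'}\otimes kH$ for $j\leq m$. This bundle has rank $r_j=\binom{j+2}2$ and carries two metrics, one from $V$ and one from $\omega$. Let $e^{r_j\delta_j}$ be the determinant of the first relative to the second. Then $e^{-\delta_0}=B$, and the Gram determinant of the $m$-jet map is at most $\exp(Crm-\sum r_j\delta_j)$.

The second fundamental form $\beta_j$ of $\cK_j$ is, up to sign, the derivative $\operatorname{Sym}^j\Omega\to\operatorname{Sym}^{j-1}\Omega\otimes\Omega$. Take $\omega$-orthonormal bases that diagonalize the metrics from $V$. By Schur's lemma, the matrix of squared norms of the entries of the derivative has constant row sums and constant column sums. Its total is $j^2r_j$. The inequality of the arithmetic and geometric means gives
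\[
\delta_{j-1}-\delta_j\leq\log\bigl(|\beta_j|^2/j^2r_j\bigr).
\]
By the Chern--Weil formula, $\int|\beta_j|^2d\mu$ is at most $C$ times the degree of the bundle of $(j-1)$-jets. Since $K_{X'}=0$, this is at most $Ckjr_j$. So we may take $\theta=C+\frac1k\sum_{j=1}^m\log(1+|\beta_j|^2/j^2r_j)$. Jensen's inequality bounds its integral by $C+\frac1k\sum_j\log(1+Ck/j)$, which is bounded.

\step{Step 2.} We prove ($*$).

Let $0\leq w\leq\Lambda$ be a $1$-Lipschitz function. Compare the $L^2(\mu)$-norms on $V$ with weights $e^{-2k(\psi+w)}$ and $e^{-2k\psi}$. The singular values of the first relative to the second are $e^{-k\lambda_l}$, with $0\leq\lambda_l\leq\Lambda$. Let $\psi'$ be the largest $\omega$-plurisubharmonic function below $\psi+w$. By \cite[Theorem A]{berman-boucksom}, the average of the $\lambda_l$ tends to the difference of the Monge--Amp\`ere energies of $\psi'$ and $\psi$. By concavity, this is at least $\int(\psi'-\psi)\mathrm{MA}(\psi')=\int w\,\mathrm{MA}(\psi')$.

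Put $\Theta=\mathrm{MA}(\psi)-\mathrm{MA}(\psi')$. Integration by parts, the Cauchy--Schwarz inequality and $dw\wedge d^cw\leq C\omega$ give
\[
\Bigl(\int w\,\Theta\Bigr)^2\leq C\int(\psi'-\psi)\,\Theta\leq C\int w\,\Theta.
\]
So the average of the $\lambda_l$ is at least $\Lambda-\Lambda\nu-C$, where $\nu$ is the $\mathrm{MA}(\psi)$-measure of $\{w<\Lambda\}$. Since $\dim V\leq3\varepsilon^{-3}r$, the average of the $r$ smallest is at least $\Lambda-3\varepsilon^{-3}(\Lambda\nu+C)$.

We apply (\ref{eq--plucker}) to the first norm, for which $B\leq e^{2k(\psi+w+o(1))}$. On the set $\{w=0\}$ we obtain
\[
\Phi\leq\psi-\Lambda+3\varepsilon^{-3}(\Lambda\nu+C)+\theta+C-\frac\varepsilon8\log\int|\Omega|^2.
\]

Fix an integer $J\geq18\varepsilon^{-3}$, and divide $X'$ into $J$ concentric annuli of measure $1/J$. If the diameter is large, Bishop--Gromov comparison shows that each annulus has width at least $\Lambda$. For each annulus let $w$ be the distance to it, truncated at $\Lambda$. The corresponding numbers $\nu$ add up to at most $3$. Integrating over each annulus and summing, we obtain ($*$) with $\Lambda/2-CJ$ in place of $g$. It remains to take $\Lambda$ large.

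\step{Step 3.} We choose the specialization.

Fix an affine open set $U\subset X$ with \'etale coordinates $x$ vanishing at a point $o$. These data and $\Omega$ are defined over the fraction field of a domain $A$ finite over $\mathbb Z[t_1,\dots,t_d]$. By Eisenstein's theorem, we can rescale $x$ and $\Omega$ so that $dx/\Omega$ and a set of generators of $\OO(U)$ have Taylor series in $A[[x]]$.

The specializations to $\overline{\mathbb Q}$ that send the $t_i$ to roots of unity are Zariski dense and have bounded height. Choose one for which $X'$, $H$, $Y$ and $M$ keep their properties, and let $K$ be a number field over which the result is defined. In the fixed family of $X$, the integral $\int|\Omega|^2$ is bounded below by the inverse of a polynomial in the absolute values of the coordinates of the base, by \L ojasiewicz's inequality. So the average of $\log\int|\Omega|^2$ over the embeddings of $K$ is at least $-h$, where $h\geq0$ depends only on $X$.

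Since $X'$ and $X$ are isomorphic in codimension one, a suitable rational trivialization identifies the sections of $kH$ with regular functions on $U$. Call a section \emph{integral} if its Taylor series lies in $\OO_K[[x]]$. Every section has a nonzero integral multiple. Products and Wronskians of integral sections are integral.

For a finite set $\Sigma$ of nonzero integral sections of $kH$, let $h(\Sigma)$ be the average over the embeddings of $\int\frac1k\log\max_{s\in\Sigma}|s|\,d\mu$. This is bounded below independently of $k$ and $\Sigma$. Indeed, each $s$ has a nonzero Taylor coefficient of order $O(k)$, and it is an algebraic integer. Cauchy's estimate and the product formula then bound the average of $\frac1k\log\sup|s|$ from below. Finally, $\sup\varphi-\int\varphi\,d\mu$ is bounded on $\omega$-plurisubharmonic functions.

\step{Step 4.} We iterate the Wronskian.

Put $M'=M+\frac\varepsilon4K_Y$, where $K_Y$ is the effective exceptional divisor of $\pi^*\Omega$. Then $H^0(kM)\subset H^0(kM')\subset H^0(kH)$. For large $k$, the system $|kM|$ separates $\varepsilon k$-jets everywhere. So its Wronskians form a base point free subsystem of $|rkM'|$. Call $\Sigma$ \emph{admissible} if its span contains a base point free subsystem of the corresponding multiple of $M'$. Such sets exist.

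Let $\Sigma$ be admissible. The section ring of $M'$ is finite over the ring generated by the free subsystem. So there is a finite set $\Sigma_0$ of integral sections such that, for every $j$, the span of the products $\Sigma^j\Sigma_0$ contains all sections of the corresponding multiple of $M'$, and hence of $M$. For large $j$, the set $\Sigma'$ of nonzero Wronskians of these products is therefore admissible.

Suppose that the diameter exceeds $D(\varepsilon,h+3)$ at every embedding. At each embedding apply ($*$) with $\psi=1+\max(\varphi,-c)$, where $\varphi$ is the integrand defining $h(\Sigma)$ and $c$ is large. For large $j$ we get $h(\Sigma')\leq h(\Sigma)-1$. Repeating this contradicts the lower bound of Step 3.
\end{proof}

\subsection{Integral classes from bounded diameter}

\begin{prop}\label{prop--class}
Let $X_i$ be strict Calabi--Yau threefolds with ample classes $H_i$, $1\leq H_i^3\leq2$, whose Ricci-flat metrics $\omega_i$ have bounded diameters. Then there is a constant $C$ such that, for infinitely many $i$, there is $0\neq\alpha_i\in N^1(X_i)$ with $CH_i\pm\alpha_i$ ample.
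\end{prop}

\begin{proof}
Let $Z$ be a limit as in Theorem \ref{thm--limit}, with K\"ahler form $\omega$ on $\mathcal R$. The limit holomorphic volume form is nowhere zero and square integrable. So $Z$ has canonical, hence rational, singularities.

We first show that $\omega$ has a potential near every $z\in Z$. Take a finite map $f$ from a neighbourhood $U$ of $z$ to a ball. The positive current $f_*\omega$ extends across codimension two, and $\omega\leq f^*f_*\omega$. So $\omega$ extends to a closed positive current on a resolution of $U$. As the singularities are rational, this current is the curvature of a singular metric on a real combination of line bundles.

After shrinking $U$, there is a small projective modification $U^+\to U$ on which that combination is relatively ample \cite{fujino}. Thus $\omega=g^*\omega_0+dd^c\varphi$. Here $g$ maps $U^+$ to a product of projective spaces and embeds the fibre over $z$, the form $\omega_0$ is K\"ahler, and $\varphi$ is quasi-plurisubharmonic on $U^+$.

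Put $e=\operatorname{tr}_\omega g^*\omega_0$ and $\Delta=\operatorname{tr}_\omega dd^c$. The Chern--Lu inequality gives $\Delta\log e\geq-Ae$ for some $A$, and $\Delta\varphi=3-e$. So $u=(e\exp(-A\varphi))^\delta$ satisfies $\Delta u\geq-3A\delta u$.

For small $\delta$ we have $u\in L^5$. Indeed, small powers of $\exp(-\varphi)$ are integrable. Also, $e$ is bounded by a combination of terms $\sum|\nabla f_l|^2/\sum|f_l|^2$ with $f_l$ holomorphic, and $\nabla f_l\in L^2$. By (R), $u$ is bounded, and hence so is $e$. Thus $g$ is Lipschitz on $\mathcal R$ and extends continuously to $z$. So the fibre of $U^+$ over $z$ is a point, and $\omega$ has a potential. By (R) applied to $\sqrt{1+\varphi^2}$, local potentials are bounded, and then their gradients lie in $L^2$.

The potentials define a real \v Cech $2$-cocycle $c$ on a finite cover of $Z$. Let $\rho_a$ be a subordinate Lipschitz partition of unity, and put $\beta(c)=\sum c_{abd}\,\rho_a\,d\rho_b\wedge d\rho_d$. With the usual normalization, $\beta(c)-\omega$ is the differential of an $L^2$ form on $\mathcal R$. Using the cut-off functions, we get $\int\beta(c)\wedge\omega^2=\int\omega^3\neq0$. Now $c$ is a real combination of integral cocycles on the nerve. So some integral cocycle $c'$ also has $\int\beta(c')\wedge\omega^2\neq0$.

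For large $i$, transplant the $\rho_a$ to uniformly Lipschitz smooth partitions of unity on $X_i$, mapping $X_i$ to the same nerve. The resulting forms $\beta_i(c')$ are uniformly bounded, and represent classes $\alpha_i\in H^2(X_i,\mathbb Z)=N^1(X_i)$. They converge weakly to $\beta(c')$ on $\mathcal R$, so $\alpha_i\cdot H_i^2\neq0$ for large $i$. Finally, $|\alpha_i\cdot\Gamma|\leq C'H_i\cdot\Gamma$ for all curves $\Gamma$, and we take $C=C'+1$.
\end{proof}

\subsection{Reduced classes}

\begin{thm}\label{thm--reduced}
On a strict Calabi--Yau threefold, the reduced classes have bounded volume.
\end{thm}

\begin{proof}
Suppose there is a sequence of reduced classes $L$ with $\vol(L)\to\infty$. We fix a nonprincipal ultrafilter and omit the index. All statements hold for almost all terms. The notation $a\lesssim b$ and the constants $c,C$ are uniform along the sequence.

\step{Step 1.} We study a very general point, and reduce to nef classes.

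Apply Proposition \ref{prop--wronskian}(1) with $P=X$ to a sufficiently divisible multiple of $L$. A sheaf $\cF$ as in that statement would have $0\leq c_1(T_X/\cF)\leq L/2$, hence $c_1(\cF)=0$. This contradicts stability. So the moving Seshadri constant and the maximal multiplicity of $L$ at a very general point are both comparable to $\vol(L)^{1/3}$.

By Nadel vanishing, $|L|=|K_X+L|$ then separates jets of order tending to infinity. So the volume of its mobile part tends to infinity. The mobile part is again reduced, and it is nef on some minimal model.

From now on $X$ denotes this varying model, and $L$ is nef. Put $R=(L^3)^{1/3}$ and $H=L/R$, and measure degrees by $H$. Then:
\begin{itemize}
\item[(i)] At a very general point, the Seshadri constant and the maximal multiplicity of $H$ are bounded above and below by positive constants.
\item[(ii)] An integral class $\alpha$ with $0\leq\alpha\lesssim H$ is zero.
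\end{itemize}
An irreducible curve is \emph{short} if its degree tends to zero. A subscheme is \emph{short} if it lies in an infinitesimal neighbourhood of bounded order of boundedly many short curves.

\step{Step 2.} There is $\eta>0$ such that no surface $S$ is covered by smooth rational curves of degree at most $\eta$ whose conormal summands have degree at most $3$.

Reduce modulo $p$. By (i), the bundle $F_*(kL)$ is generically generated by sections for some $k$ with $kR\leq Cq$. Let $\Gamma$ be one of the curves, $z$ a coordinate along it at a point, and $s=\lfloor q/8\rfloor$. The fibre of $F_*(kL)$ at this point has the quotient $\OO/(I_\Gamma^s,z^q)$, of dimension $q\binom{s+1}2$. The image of the global sections in this quotient has dimension at most
\[
h^0(\OO/I_\Gamma^s\otimes kL)\leq(3s+C\eta q+1)\tbinom{s+1}2.
\]
For small $\eta$, the evaluation map thus has corank at least $cq^3$ along $S$. Taking the determinant of $q^3$ general sections and using (\ref{eq--frob}), we get $S\lesssim H$. This contradicts (ii).

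It follows that the contraction defined by $L$ is small. Otherwise, after $L$-trivial flops, some divisor $S$ is contracted by an $L$-trivial extremal contraction. If $S$ maps to a curve, it is covered by smooth rational curves of degree zero with conormal bundle $\OO\oplus\OO(2)$, which we have excluded. If $S$ maps to a point, then $S^3\leq9$ \cite{wilson}. So $\vol(L-S)\geq R^3-9$, and $L$ is not reduced.

\step{Step 3.} We bound the genus of subschemes.

Let $\fa$ define a subscheme $Z$ of dimension at most one and degree $d$. Let $\tau$ be the supremum of $j/kR$ over the pairs with $H^0(\fa^j\otimes kL)\neq0$. Let $\sigma\leq\tau$ be the supremum over those pairs for which this system has no fixed component. We claim that there is an absolute constant $m$ such that
\begin{equation}\label{eq--mobile}
\text{if $R\tau\geq20$, then $H^0(\fa^{\lfloor R\tau/4\rfloor}\otimes mL)$ has no fixed component, so $\sigma\gtrsim\tau$.}
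\end{equation}
Take $D\sim_{\mathbb Q}L$ that almost attains $\tau$. Since $L$ is reduced, $\lfloor D/2\rfloor=0$. So the multiplier ideal $\mathcal J(D/2)$ is trivial in codimension one. It lies in $\fa^{\lfloor R\tau/4\rfloor}$ by Skoda's theorem. A bounded multiple of $L$ is free \cite{kollar-bpf}. Nadel vanishing and Castelnuovo--Mumford regularity, applied on the small contraction defined by $L$, now give (\ref{eq--mobile}).

Next we show that
\begin{equation}\label{eq--genus}
\tau^{-3}\leq6\bigl(\chi(\OO_Z)+Cd/\sigma\bigr).
\end{equation}
Reduce modulo $p$, and let $Z^{[q]}=V(\fa^{[q]})$. It lies in a complete intersection of two members of $|kL|$, with $kR\approx5q/\sigma$. By the Koszul complex, $3kL$ has no $H^1$ on this complete intersection, and hence none on $Z^{[q]}$. By (\ref{eq--frob}),
\[
h^0(Z^{[q]},k'L)\leq h^0(Z^{[q]},3kL)\leq q^3\bigl(\chi(\OO_Z)+Cd/\sigma\bigr)\qquad(k'\leq k).
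\]
Fix $t>\tau$ before choosing $p$, and take $k'=\lfloor q/tR\rfloor$. No nonzero section of $k'L$ vanishes on $Z^{[q]}$, and $h^0(k'L)\sim q^3/6t^3$. This proves (\ref{eq--genus}).

We deduce that
\begin{equation}\label{eq--castelnuovo}
\chi(\OO_Z)\geq-Cd^{3/2}\quad\text{if $Z$ is short or $\sigma\gtrsim1/R$.}
\end{equation}
We may assume that $\chi(\OO_Z)\leq0$. By (\ref{eq--genus}), it suffices to show that $1/\sigma\lesssim\sqrt d$. If $R\tau\geq20$, this follows from (\ref{eq--mobile}) and (\ref{eq--genus}). Otherwise $R^3\lesssim d/\sigma$. When $\sigma\gtrsim1/R$, this gives $1/\sigma\lesssim R\lesssim\sqrt d$. When $Z$ is short it is impossible. Indeed, the image of $Z_{\rm red}$ under a bounded free multiple of $L$ is cut out by hypersurfaces of degree $O(R)$, so $1/\sigma=O(R^2)$.

For short $Z$, the same argument shows that $\tau\to\infty$ if $\chi(\OO_Z)=0$, and that $\tau\gtrsim1$ if $\chi(\OO_Z)=1$.

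\step{Step 4.} Let $\fa$ be the ideal of a point or of a short smooth rational curve. Let $\Gamma\not\subset V(\fa)$ be an irreducible curve of degree $d$, and let $e$ be the degree of the divisor cut out by $\fa$ on its normalization. We show that
\begin{equation}\label{eq--mult}
e\lesssim1+d.
\end{equation}

We have $\tau(\fa)\gtrsim1$. So (\ref{eq--mobile}) gives a subsystem of $|mL|$ without fixed component, contained in $\fa^{j_0}$ with $j_0\gtrsim R$. If $\Gamma$ is not in its base locus, then $j_0e\leq mRd$ and we are done.

Otherwise $d\lesssim R^2$, so $j=\lceil c\sqrt{1+d}\,\rceil\leq j_0$ for small $c$. The subscheme $Z=V(\fa^j\cap I_\Gamma)$ has $\sigma\gtrsim1/R$ and degree $\lesssim1+d$. Moreover
\[
\chi(\OO_Z)=\chi(\OO/\fa^j)+\chi(\fa^j\OO_\Gamma)\leq j^3+1-je.
\]
Now (\ref{eq--castelnuovo}) gives (\ref{eq--mult}).

\step{Step 5.} Every short subscheme $Z$ has $H^1(\OO_Z)=0$.

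Otherwise $\omega_Z$ has a nonzero section. Replace $Z$ by the subscheme defined by its annihilator. Then $Z$ is Cohen--Macaulay, and $\OO_Z\to\omega_Z$ is injective with finite cokernel. So $\chi(\OO_Z)\leq0$. By Step 3 we have $\chi(\OO_Z)=0$, hence $\omega_Z\simeq\OO_Z$, and $\tau\to\infty$.

Serre's construction gives a rank two bundle that is an extension of $I_Z$ by $\OO_X$. On $U_0=X\setminus Z$ the extension has a class $u\in H^1(U_0,\OO)$. It is nonzero, since otherwise the bundle would be trivial. Let $P\to U_0\times U_0$ be the $\mathbb G_a$-torsor of $\mathrm{pr}_1^*u-\mathrm{pr}_2^*u$. The diagonal lifts to $\widetilde\Delta\subset P$, and the exchange of the factors lifts to $P$.

We construct many sections on $P$. On a log resolution $Y$ of $I_Z$, with $I_Z\OO_Y=\OO(-G)$, the class $u$ extends to $H^1(Y,\OO(2G))$. Fix a large constant $t$. Since $H-2tG$ is big, we may assume that there is an $\mathbb R$-divisor $G'$ with normal crossing support such that $G'-G$ is effective and $H-2tG'$ is nef. For $0\leq s\leq t$, the class $H-sG'$ is nef with volume at least $1/8$.

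Let $w$ be a local fibre coordinate on $P$, and let $k$ be such that $kH$ is integral. The polynomials $\sum_{j\leq tk/2}f_jw^j$ with
\[
f_j\in\OO\bigl(K_{Y\times Y}+\lceil k(H\boxplus H)-2j(G'\boxplus G')\rceil\bigr)
\]
form a vector bundle on $Y\times Y$. By Kawamata--Viehweg vanishing it has $\gtrsim tk^7$ sections.

Apply Fujita approximation to the graded series of all sections of $k(H\boxplus H)$ on $P$ of degree at most $tk$ in $w$. We obtain data as in Proposition \ref{prop--wronskian}, invariant under the exchange. Rescale so that $N=H\boxplus H$. Then $v=\vol(N')\gtrsim t$.

We claim that $T\lesssim v^{1/7}$. If not, let $\cF$ be as in Proposition \ref{prop--wronskian}(1). It has $c_1(\cF)=0$ by (ii). By stability and symmetry, its image in $T_{X\times X}$ is zero or, in codimension one, everything.

In the second case $\cF$ is a connection on $P$, and it gives a connection on the torsor of $u$. This is flat, because $U_0$ has no $2$-forms. So $u$ comes from $H^1_{\rm dR}(U_0)=0$, which is absurd. In the first case, some section has normalized multiplicity at least $T/2$ along a very general fibre of $P$. Its leading coefficient in $w$ is a section on $X\times X$ with at least the same multiplicity. Since $T\geq v^{1/7}$, this contradicts (i) for large $t$. The claim follows.

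The normal bundle of $\widetilde\Delta$ is an extension of $T_X$ by $\OO$. The Mehta--Ramanathan theorem and Lemma \ref{lem--count}, applied to an ample class close to $H$, give $h^0(\operatorname{Sym}^j\Omega_X\otimes2kH)\lesssim(j+1)^2k^3$. So vanishing to order $sk$ along $\widetilde\Delta$ imposes $\lesssim s^4k^7$ conditions. Therefore $S\gtrsim v^{1/4}$, and $S-3T$ is as large as we please. Restricting the class in Proposition \ref{prop--wronskian}(2) to a very general fibre over $X$, we contradict (i).

\step{Step 6.} We control the tangent bundle.

By Step 5, after decreasing $\eta$, every curve of degree at most $\eta$ is smooth and rational. Its conormal summands have degrees in $[-1,3]$, since a quotient of degree at most $-2$ would define a double structure with $H^1(\OO)\neq0$. By Step 2 there are finitely many such curves. By (\ref{eq--mult}), the Seshadri constant of $H$ is at least $3\epsilon$ at all points outside them, for some constant $\epsilon>0$.

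Let $\Gamma$ be a smooth curve mapping onto any other curve of $X$. Put $d=\deg H|_\Gamma$ and $\mu=\mu_{\max}(T_X|_\Gamma)$. We claim that $\mu\lesssim d$. Passing to a cover, choose a line subbundle $\mathcal L\subset T_X|_\Gamma$ of degree at least $\mu/2$. Note that $\mu_{\max}(\Omega_X|_\Gamma)\leq2\mu$.

Let $k$ be large, $n=\lfloor\epsilon k\rfloor$ and $\ell=h^0(kH)$. Let $\cK\subset H^0(kH)\otimes\OO_\Gamma$ be the kernel of the map to $(n-1)$-jets. Its slopes are nonpositive and its degree is at least $-\ell kd$. So for any $\theta>0$, it has a subbundle $\cK'$ of corank at most $\theta\ell$ with $\mu_{\min}(\cK')\geq-kd/\theta$.

Give weight $1$ to a coordinate along $\mathcal L$, and weight $2$ to two coordinates whose differentials vanish on $\mathcal L$. Let $\mathcal Q$ be the bundle of jets of $kH$ of order at least $n$, modulo those of weight at least $1.1n$. It has rank $\gtrsim k^3$, and $\cK\to\mathcal Q$ is generically surjective. It is filtered by the bundles $\operatorname{Sym}^a\mathcal L^\perp\otimes\mathcal L^{-b}\otimes kH$ with $a\leq0.1n$ and $b\geq0.9n$. Hence $\mu_{\max}(\mathcal Q)\leq kd-n\mu/4$. For a small constant $\theta$, the map $\cK'\to\mathcal Q$ is nonzero. This proves the claim.

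Let $S$ be a general member of a bounded free multiple $m_0L$. By the claim, $\Omega_X\langle CH\rangle$ and $T_X\langle CH\rangle$ are ample on $S$. Positivity of the second Segre class gives $c_2(X)\cdot H\leq6C^2$.

\step{Step 7.} Let $\mathcal E$ be $\Omega_X$ or $T_X$. We show that there is a constant $C_0$ such that
\begin{equation}\label{eq--quot}
\chi(Q)\geq-C_0
\end{equation}
for every quotient $Q$ of $\mathcal E$ that is a sheaf on a short subscheme. The point is that $C_0$ does not depend on the bounds defining that subscheme.

Reduce modulo $p$, and put $\cG_k=F^*\mathcal E\otimes kL$. We first prove that $H^1(S,\cG_k^\vee)=0$ when $\delta=Cq/kR$ is at most a small absolute constant. We follow Mumford's proof of Kodaira vanishing for surfaces.

Suppose $0\to\OO_S\to\mathcal W\to\cG_k|_S\to0$ is not split. Its Frobenius pullbacks are not split either, since the pullbacks of $\cG_k^\vee$, tensored with $\Omega_S$, have no sections. So by \cite{langer} we may assume that the Harder--Narasimhan factors of $\mathcal W$ satisfy Bogomolov's inequality.

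Put $h=kL|_S$, and divide slopes by $h^2$. The four slopes of $\mathcal W$, counted with multiplicity, lie in $[0,1+\delta]$ and add up to $3$. By Bogomolov's inequality and the Hodge index theorem, their squares add up to at least $2\operatorname{ch}_2(\mathcal W)/h^2\geq3-12\delta^2$. So exactly one slope is $O(\delta)$.

Thus $\mathcal W$ has a quotient of rank one with determinant $D$, where $h\cdot D=O(\delta)h^2$. The map from $\OO_S$ to this quotient is nonzero, so $D$ is effective. It is nonzero because the extension is not split. The induced map $\cG_k\to\OO_D(D)$ is generically surjective, so $D^2\geq(1-\delta)h\cdot D$. But the Hodge index theorem gives $D^2\leq O(\delta)\,h\cdot D$, a contradiction.

By duality, $H^i(S,\cG_k)=0$ for $i>0$ and $k\geq k_0$, where $k_0R\asymp q$. For $k\gg0$, the groups $H^2(X,\cG_k)$ and $H^3(X,\cG_k)$ vanish, since the contraction defined by $L$ is small. By the restriction sequences they vanish for all $k\geq k_0$, and $h^1(\cG_{k+m_0})\leq h^1(\cG_k)$.

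For $k_0\leq k<k_0+m_0$, Lemma \ref{lem--count} gives $h^0(\cG_k)\lesssim q^3$. Riemann--Roch gives $-\chi(\cG_k)\lesssim q^3$, because $c_2\cdot H$ is bounded and $c_3(X)$ is fixed. So $h^1(\cG_k)\leq C_1q^3$ for all $k\geq k_0$.

A short subscheme has $\sigma$ bounded below, by Steps 3 and 5. So $F^*Q$ is a sheaf on a complete intersection of two members of $|kL|$, with $kR=O(q)$. The Koszul complex gives $h^1(F^*Q\otimes(2k+k_0)L)\leq C_1q^3$. The degree of $Q$ tends to zero, so (\ref{eq--frob}) gives (\ref{eq--quot}) with $C_0=C_1+1$.

\step{Step 8.} We conclude.

Apply (\ref{eq--quot}) to the image of $\Omega_X\to\bigoplus\omega_{C_j}$, for distinct short curves $C_j$. It shows that there are at most $C_0$ of them. Let $Z$ be their union. All other curves have degree bounded below by a positive constant.

For each order, the infinitesimal neighbourhoods of $Z$ form a bounded family. Their ultraproducts define a smooth formal threefold $\XX$ over an ultrapower of $\mathbb C$. By Step 5, $H^1(\OO_\XX)=0$. Hence dividing a sheaf on a projective subscheme of $\XX$ by the subsheaf generated by its sections does not change $H^1$. Repeating this until no section is left, and using (\ref{eq--quot}), we get $h^1(\Omega_\XX)\leq C_0$ and $h^1(T_\XX)\leq C_0$.

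So Proposition \ref{prop--contract} applies to each connected component of $\XX$. On each contracted singularity, choose an ideal primary to the maximal ideal whose blow-up is smooth and dominates the small resolution. Its inverse image on $\XX$ is determined by a neighbourhood of finite order, and so are these properties. It therefore defines a blow-up $\pi\colon Y\to X$, with $Y$ smooth, and an effective divisor $G$ with support $\pi^{-1}(Z)$. A fixed multiple of $-G$ is very ample on this support.

A curve $\Gamma$ in the support of $G$ has multiplicities $\lesssim-G\cdot\Gamma$. For any other curve, (\ref{eq--mult}) shows that $G\cdot\Gamma$ and all multiplicities are $\lesssim H\cdot\Gamma$. So for a small rational constant $c$, the Seshadri constants of $\pi^*H-cG$ are bounded below at all points.

Choose a $\mathbb Q$-divisor $H'$ with $H'-H$ ample, $H'\leq2H$ and $H'^3\leq2$. Then $(X,H')$ is $\varepsilon$-positive for a fixed $\varepsilon$. By Propositions \ref{prop--height} and \ref{prop--class}, for infinitely many terms some specialization carries an integral class $\alpha\neq0$ with $CH'\pm\alpha$ ample. Since $H^2(\OO)=0$ and ampleness is open, the same holds on $X$. For large $R$ the classes $L\pm\alpha$ are then big. So $L$ is not reduced, a contradiction.
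\end{proof}

\subsection{Cones and models}

For a Calabi--Yau threefold $X$, consider the following property.
\begin{itemize}
\item[(P)] There are finitely many rational polyhedral cones, each contained in the nef cone of a minimal model, whose $\Bir(X)$-translates cover $\Mov(X)\cap\Bigc(X)$.
\end{itemize}
If $K_X\sim0$ and $H^1(\OO_X)=0$, then $X$ is factorial and has a smoothing $X_t$ with $N^1(X_t)=N^1(X)$ \cite{namikawa-steenbrink}. Flops deform along it \cite[11.10]{kollar-mori}.

\begin{lem}\label{lem--P}
Let $X$ be a Calabi--Yau threefold with $K_X\sim0$ and $H^1(\OO_X)=0$, whose reduced classes have bounded volume. Then $X$ satisfies {\rm(P)}. So does every Calabi--Yau threefold that is isomorphic in codimension one to the quotient of $X$ by a finite group $G\subset\Bir(X)$.
\end{lem}

\begin{proof}
\step{Step 1.} The reduced classes form finitely many orbits.

Let $L$ be reduced, with ample model $(\overline X,\overline L)$. The negative part of $L$ has coefficients less than one, so $L$ is the round-up of the pullback of $\overline L$. It therefore suffices to show that these ample models fall into finitely many isomorphism classes. They are bounded by \cite{birkar}, since $\overline L$ is an ample Weil divisor of bounded volume on a canonical variety with $K\sim0$.

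We use periods, as in \cite{szendroi}. By Noetherian induction we may assume that they are dense in a family over a smooth irreducible base, with a simultaneous resolution. At each of these points, the transcendental lattice in $H^3$ of a resolution of $X$ has an isometric Hodge embedding into $H^3$ of the fibre. These embeddings are Hodge classes of fixed norm. By \cite{cdk}, one of them is defined over a finite cover of the base. So $H^{3,0}$ is constant there, and the family is birationally isotrivial \cite{kawamata-kodaira}.

There are only countably many polarized canonical Calabi--Yau varieties in this birational class. Hence the fibres over some dense open set are all isomorphic, as required.

By Theorem \ref{thm--looijenga}, the translates of a rational polyhedral cone $\Pi_0$ of pseudo-effective classes cover $\Bigc(X)$. Enlarge $\Pi_0$ so that it contains an open set of ample classes.

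\step{Step 2.} The cone $\Pi=\Pi_0\cap\Mov(X)$ is rational polyhedral.

Inside the big cone, each facet of $\Mov(X)$ comes from the extremal contraction of a divisor $E$ on a minimal model. By bend and break, $E$ is covered by contracted curves $\ell$ with $-4\leq E\cdot\ell<0$. Let $e$ be an integral generator of $\Pi_0$. Then $e\cdot\ell$ is at least $-4$ times the coefficient of $E$ in the negative part of $e$. So the integers $e\cdot\ell$ are bounded below. By Dickson's lemma, finitely many of the inequalities $\ell\geq0$ imply all the others on $\Pi_0$.

\step{Step 3.} The cone $\Pi$ is covered by finitely many nef cones.

Each minimal model $X'$ defines an integral linear form $c_2(X')$, which is nonnegative on $\Nef(X')$ \cite{miyaoka}. The flop of curves that are negative on $\xi$ strictly decreases $c_2\cdot\xi$. In the smooth case the change is $2\sum\xi\cdot C_j$, summed over the curves of a general local deformation. The singular case follows by smoothing.

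So all these forms are nonnegative on $\Mov(X)$. A big movable class $\xi$ is nef exactly on those models that minimize $c_2(X')\cdot\xi$. By Dickson's lemma again, the minimum on $\Pi$ is attained among finitely many models. Its domains of linearity give (P).

\step{Step 4.} We pass to the quotient.

The movable and big cones of the quotient are the $G$-invariant parts of those of $X$, and the normalizer of $G$ acts on it birationally. The action of $\Bir(X)$ on $N^1(X)$ has finite kernel. If $\gamma\Pi$ contains an invariant big class, then $\gamma^{-1}G\gamma$ lies in a fixed finite set, by Theorem \ref{thm--looijenga}. So such elements $\gamma$ form finitely many cosets of the normalizer.

Take the invariant parts of the corresponding translates of the cones of Step 3, keeping those that contain big classes. The ample model of an interior point of such a cone carries an action of $G$. The cone is nef on a $\mathbb Q$-factorial terminalization of the quotient of this model. This gives (P).
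\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--cone}]
We first show that (P) holds. For finite quotients of an abelian threefold, or of the product of a K3 surface and an elliptic curve, it follows from \cite{gachet} and \cite{glsw}. Together with the Beauville--Bogomolov decomposition, Theorem \ref{thm--reduced} and Lemma \ref{lem--P}, this proves (P) for all smooth $X$.

In general, let $\widetilde X$ be a $\mathbb Q$-factorialization of the index one cover of $X$. If $H^1(\OO_{\widetilde X})\neq0$, its Albanese map is an \'etale fibre bundle \cite{kawamata-kodaira}. Then the cover is smooth, and $X$ is one of the quotients just mentioned.

Otherwise let $X_t$ be a very general fibre of a smoothing of $\widetilde X$. Let $L$ be reduced on $\widetilde X$, with positive part $\xi$. Since flops deform, $\xi$ is movable on $X_t$ with the same volume. By (P) for $X_t$, a translate of $\xi$ is a nonnegative combination of finitely many fixed integral classes. Some coefficient is at least $c\vol(\xi)^{1/3}$. So there is an integral $\alpha\neq0$ with $0\leq c\vol(\xi)^{1/3}\alpha\leq\xi$ on $X_t$, and by semicontinuity on $\widetilde X$. Hence $\vol(L)$ is bounded. Lemma \ref{lem--P} now gives (P) for $X$.

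The first assertion follows by applying Theorem \ref{thm--looijenga} to the sum of the cones in (P). An ample class on any minimal model lies in a translate of one of these cones. So that model is isomorphic to one of the finitely many occurring in (P), which is the third assertion. Finally, take the cones whose model is isomorphic to $X$, and move them into $\Nef(X)$. Their $\operatorname{Aut}(X)$-translates cover the ample cone, and Theorem \ref{thm--looijenga} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main}]
If $\kappa=-\infty$ there is no minimal model. If $\kappa>0$ the result is in \cite{kawamata-cone}. If $\kappa=0$, a minimal model has $K\equiv0$ by abundance for threefolds, and Theorem \ref{thm--cone} applies.
\end{proof}

\section{Examples}\label{sec4}

\begin{exam}\label{exam--1}
Models have to be counted up to abstract isomorphism. Let $V$ be a general hypersurface of multidegree $(2,2,2,2)$ in $(\mathbb P^1)^4$. Then $\operatorname{Aut}(V)$ is finite and $\Bir(V)$ is infinite \cite{cantat-oguiso}. So $V$ has infinitely many marked minimal models.
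\end{exam}

\begin{exam}\label{exam--2}
Finiteness does not extend to the lc pairs considered in \cite{hashizume}. Let $V$ be as above, with an ample divisor $A$. For $g\in\Bir(V)$, let $X_g=\mathbb P_V(\OO\oplus\OO(g^*A))$, and let $\Delta_g$ be the sum of the two disjoint sections. Then $(X_g,\Delta_g)$ is log smooth and $K_{X_g}+\Delta_g\sim0$.

The map $g$ lifts to a small birational map $X_g\dashrightarrow X_{\rm id}$. It preserves the boundaries, and is an isomorphism at the generic points of both lc centers. So these pairs are log minimal models of one pair, and any two satisfy the hypotheses of \cite[Theorem 1.1]{hashizume}. However, the normal bundles of the sections determine $\pm g^*A$ up to $\operatorname{Aut}(V)$, and the orbit of $A$ is infinite. Hence they fall into infinitely many isomorphism classes.
\end{exam}

\end{document}
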